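\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\PrSt}{\mathrm{PrSt}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\CMon}{\mathrm{CMon}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\SH}{\mathrm{SH}}
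\newcommand{\tD}{\widetilde{D}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{thmx}{Theorem}

\title{Every six-functor formalism is a direct factor\\ of a K\"unneth formalism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The categorical K\"unneth formula $D(X)\otimes_{D(S)}D(Y)\simeq D(X\times_SY)$ fails for \'etale and for motivic sheaves. We show that such a failure can always be repaired. Every six-functor formalism with values in presentable stable $\infty$-categories is a direct factor of one that satisfies the K\"unneth formula. The inclusion commutes with all six operations, and the original formalism is recovered by descent. The construction categorifies Wick's formula for Gaussian random variables. It also gives a Tannaka duality theorem, with no growth hypothesis, for rigidly generated symmetric monoidal $(\infty,2)$-categories. We deduce that every local six-functor formalism on varieties, in the sense of Kuijper, is obtained by descent from a single ring object subject to two axioms. In particular, stable motivic homotopy theory has a fully faithful realization given by a ring stack over a symmetric monoidal $\infty$-category.
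\end{abstract}

\tableofcontents

\section{Introduction}

Let $\C$ be a small $\infty$-category with finite limits, such as a category of varieties. By a \emph{six-functor formalism} on $\C$ we mean a lax symmetric monoidal functor
\[D:\Corr(\C)\to\PrSt\]
from correspondences in $\C$ to presentable stable $\infty$-categories. It encodes the operations $f^*$, $f_!$ and $\otimes$, and the other three operations are their right adjoints. As in \cite{Kui}, the functor $f_!$ is defined for every morphism of $\C$.

We call $D$ a \emph{K\"unneth formalism} if the external product
\[D(X)\otimes_{D(S)}D(Y)\to D(X\times_SY)\]
is an equivalence whenever the diagonal of $S$ is a monomorphism. This covers the final object $S=*$, and it covers every $S$ if $\C$ is a 1-category. In a K\"unneth formalism, $D(X)$ is a dualizable $D(*)$-module, every colimit-preserving linear functor $D(X)\to D(Y)$ is an integral transform, and categorical traces are given by compactly supported cohomology.

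Sheaves on locally compact Hausdorff spaces satisfy the K\"unneth formula, but \'etale sheaves do not. Over an algebraically closed field, a complex on $\mathbb{A}^1\times\mathbb{A}^1$ that is built in finitely many steps from external products of constructible sheaves is lisse on a product of two dense open sets. The constant sheaf on the diagonal is not. By realization, the formula also fails for the stable motivic homotopy category $\SH$. In this article we show that, in any formalism, the formula can be restored by adding sheaves, without changing the old sheaves, their morphisms, or the six operations on them.

\subsection{Various approaches to the K\"unneth formula}

The formula has been proved for many individual theories. Ben-Zvi, Francis and Nadler treat quasi-coherent sheaves on perfect stacks \cite{BFN}. Kesting shows that it passes from a site to stacks on that site, and applies this to analytic stacks \cite{Kes}. Hemo, Richarz and Scholbach prove a version for constructible Weil sheaves, using partial Frobenius structures \cite{HRS}.

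When the formula fails, the usual remedy is to go up one categorical level. One replaces the category $D(X)$ by a formal symbol $[X]$ in a symmetric monoidal 2-category of kernels, where $[X]\otimes[Y]=[X\times Y]$ by definition. See Heyer and Mann \cite{HM} and Scholze \cite{Sch}, who build on work of Lu--Zheng and Fargues--Scholze. The category $\mathrm{AGCat}$ of Gaitsgory, Rozenblyum and Varshavsky \cite{GRV} is of this kind, and so are 2-motives. Following a proposal of Scholze, Aoki proves that the 2-category of 2-motives is freely generated by a ring stack with certain properties \cite{Aok}. This ring stack is defined over a symmetric monoidal 2-category, whereas the ring stacks of Simpson, Drinfeld and Bhatt (see \cite{Bha}) are defined over symmetric monoidal categories.

If $D$ is K\"unneth, its 2-category of kernels embeds into $D(*)$-modules; see for example \cite[Lemma 2.27]{LV}. For a general $D$, the works above do not realize the symbols $[X]$ as actual categories in a way that respects tensor products.

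\subsection{Motivation and main results}

We say that a functor is the \emph{inclusion of a direct factor} if it is equivalent to the inclusion $\mathcal A\to\mathcal A\times\mathcal A'$ of stable $\infty$-categories. Such a functor is fully faithful. The projection onto $\mathcal A$ is not required to be monoidal.

\begin{thmx}[Theorem \ref{thm:main}]\label{thmx:main}
For every six-functor formalism $D$ there is a morphism of six-functor formalisms $\iota:D\to\tD$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\tD$ is a K\"unneth formalism.
\item Each functor $D(X)\to\tD(X)$ is the inclusion of a direct factor, and $\iota$ commutes with all six operations.
\item All terms of the \v{C}ech nerve $\tD^\bullet$ of $\iota$ are K\"unneth formalisms, and $D\simeq\Tot\tD^\bullet$.
\end{enumerate}
\end{thmx}

The idea comes from probability. The delta function on the diagonal is not a finite sum of products $\eta(x)\xi(y)$, but it is the \emph{expectation} of one such product if $\eta=\xi$ is white noise. By Wick's formula, a product of Gaussian variables is a sum over partial matchings of normally ordered products \cite[Chapter 3]{Jan}. This formula involves no subtraction, so it can be categorified. We obtain
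\[\tD(Z)\simeq\prod_T D(Z\times X_T)^{h\Aut(T)},\]
where $T$ runs over the isomorphism classes of finite sets labelled by objects of $\C$ and by signs, and $X_T$ is the product of the labels. The tensor product is a sum over partial matchings, in which matched variables are restricted to the diagonal and integrated out. There are then sheaves $\eta,\xi\in\tD(X)$ such that $\Delta_!\one$ is a \emph{direct summand} of $\eta\boxtimes\xi$, and this implies the K\"unneth formula.

The construction applies to any dualizable objects of a symmetric monoidal $(\infty,2)$-category. The terms in the next statement are defined in Subsection \ref{subsect:2rings}. Presentable 2-categories of kernels, and in particular 2-motives, are examples.

\begin{thmx}[Theorem \ref{thm:tannaka}]\label{thmx:tannaka}
Every rigidly generated 2-ring $\K$ has a conservative, colimit-preserving, symmetric monoidal functor to the 2-category of modules over a presentably symmetric monoidal stable $\infty$-category $\E$. This functor is fully faithful on categories of morphisms between dualizable objects, and it identifies $\K$ with the comodules over a Hopf algebroid $\E^\bullet$ of such categories.
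\end{thmx}

One level lower, Deligne's theorem provides fiber functors for tensor categories in characteristic zero under a necessary growth condition \cite{Del}. Theorem \ref{thmx:tannaka} needs no growth condition, and no condition on the characteristic.

Our last result concerns varieties. Kuijper shows that a \emph{local} six-functor formalism, one with the usual behavior for open immersions, proper maps and closed complements, is determined by complete varieties. In characteristic zero, smooth complete varieties suffice \cite{Kui}. Theorem \ref{thmx:main} allows us to continue this reduction down to the affine line. We call a ring object $R$ in the opposite of the category of commutative $\E$-algebras a \emph{locally compact field} if its origin is closed with open complement $R^\times$, and its projective line is proper (Definition \ref{defn:field}).

\begin{thmx}[Proposition \ref{prop:classification} and Theorem \ref{thm:line}]\label{thmx:line}
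Let $k$ be a field or $\mathbb Z$.
\begin{enumerate}[label=(\roman*)]
\item Evaluation at $\mathbb A^1$ identifies the local K\"unneth formalisms on varieties over $k$ that have $D(*)=\E$ with the locally compact fields over $\E$.
\item Every local six-functor formalism on varieties over $k$ is a direct factor of the formalism of a locally compact field, and is obtained from it by descent along a Hopf algebroid.
\end{enumerate}
\end{thmx}

Part (i) adapts the transmutation construction of \cite{Bha}, \cite[Lecture X]{Sch} and \cite{Aok} to a setting without smoothness or homotopy axioms. The main point is part (ii), which says that this construction reaches every local formalism. Applied to $\SH$, it gives a ring stack over a symmetric monoidal $\infty$-category whose realization functor is fully faithful on every variety.

In all three theorems the base category grows: $\tD(*)$ is larger than $D(*)$, and it has no fiber functor to vector spaces (Remark \ref{rmk:base}). We do not decide for which $D$ the base can be left unchanged.

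\subsection{Linear overview}

\begin{itemize}
\item Section \ref{sect:prel} introduces 2-rings, proves a criterion for the K\"unneth formula, and recalls descent along split algebras.
\item Section \ref{sect:wick} constructs Wick algebras and proves Theorem \ref{thmx:tannaka}.
\item Section \ref{sect:kunneth} applies them to kernels and proves Theorem \ref{thmx:main}.
\item Section \ref{sect:local} treats local six-functor formalisms and proves Theorem \ref{thmx:line}.
\end{itemize}

\section{Preliminaries}\label{sect:prel}

From now on, ``category'' means $\infty$-category. A symmetric monoidal category is \emph{cocomplete} if it has small colimits and its tensor product preserves them in each variable. We use modules and Day convolution in this generality \cite[Sections 2.2.6, 4.5 and 4.8.1]{HA}, passing to a larger universe where necessary.

\subsection{Presentable categories and 2-rings}\label{subsect:2rings}

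The category $\PrSt$ has colimit-preserving functors as morphisms, and carries the Lurie tensor product. For a regular cardinal $\kappa$, let $\PrSt_\kappa$ be the subcategory of $\kappa$-compactly generated categories and functors that preserve $\kappa$-compact objects. The inclusions $\PrSt_\omega\to\PrSt_\kappa\to\PrSt$ are conservative, symmetric monoidal and colimit-preserving. In Sections \ref{sect:prel} and \ref{sect:wick}, $\V$ denotes any one of these cocomplete symmetric monoidal categories.

The category $\V$ is semiadditive. Its direct sum is the product of categories, and the sum $F+G$ of two morphisms is the functor $a\mapsto Fa\oplus Ga$.

\begin{defn}\label{defn:2ring}
A \emph{2-ring} is a semiadditive cocomplete symmetric monoidal category $\K$, with a colimit-preserving symmetric monoidal functor $u:\V\to\K$ that has a right adjoint $\Gamma$. A morphism of 2-rings is a colimit-preserving symmetric monoidal functor under $\V$.

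We say that $\K$ is \emph{rigidly generated} by a small family $(A_i)$ of dualizable objects if
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ preserves colimits, and the maps $V\otimes\Gamma(M)\to\Gamma(uV\otimes M)$ are equivalences,
\item the functors $\Gamma(A_i\otimes-)$ are jointly conservative.
\end{enumerate}
\end{defn}

These conditions are the analogues of having a compact unit and a set of dualizable generators. For $A$ dualizable, the category of morphisms from $A$ to $M$ is $\Hom(A,M)=\Gamma(A^\vee\otimes M)$.

The functor $\Gamma$ preserves finite direct sums, and it lifts to a lax symmetric monoidal functor $\K\to\Mod_{\Gamma(\one)}(\V)$. If $R$ is a commutative algebra in $\K$, then $\Mod_R(\K)$ is a 2-ring in which $\Gamma$ is computed on underlying objects. If $\K$ is rigidly generated by $(A_i)$, then $\Mod_R(\K)$ is rigidly generated by $(R\otimes A_i)$.

\subsection{Dominated objects}

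\begin{defn}
An object $A$ of a semiadditive category is \emph{dominated} by an object $B$ if there are morphisms $\alpha:A\to B$, $\beta:B\to A$ and $\nu:A\to A$ such that
\[\beta\alpha\simeq\id_A+\nu.\]
\end{defn}

Functors that preserve finite direct sums preserve domination. In an additive category the condition is vacuous, because one can take $\nu=-\id$. It has content in $\V$, where nonzero functors have no negatives. The following lemma is a form of the principle of Gaiotto and Johnson-Freyd that condensations are absolute \cite{GJF}.

\begin{lem}\label{lem:key}
Let $\theta:\mathcal F\to\mathcal G$ and $\theta':\mathcal F'\to\mathcal G'$ be objects of $\Fun(\Delta^1,\V)$. If $\theta$ is dominated by $\theta'$ and $\theta'$ is an equivalence, then $\theta$ is an equivalence.
\end{lem}
\begin{proof}
For $a,b\in\mathcal F$, let $\Phi_\theta(a,b)$ be the fiber of the map of mapping spectra
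\[\mathrm{map}_{\mathcal F}(a,b)\to\mathrm{map}_{\mathcal G}(\theta a,\theta b).\]
A morphism $\phi:\theta\to\theta''$ in $\Fun(\Delta^1,\V)$ induces maps $\phi_*:\Phi_\theta(a,b)\to\Phi_{\theta''}(\phi a,\phi b)$. They are natural in $a$ and $b$, and compatible with composition and homotopies.

Choose $\alpha,\beta,\nu$ as in the definition. The morphism $\id+\nu$ is the composite of $(\id,\nu):\theta\to\theta\oplus\theta$ and the codiagonal. So $(\id+\nu)_*$ is the composite
\[\Phi_\theta(a,b)\xrightarrow{(\id,\nu_*)}\Phi_\theta(a,b)\oplus\Phi_\theta(\nu a,\nu b)\to\Phi_\theta(a\oplus\nu a,\,b\oplus\nu b),\]
where the second map includes the two diagonal blocks. This composite has a retraction. It also factors through $\Phi_{\theta'}(\alpha a,\alpha b)=0$, since $\id+\nu\simeq\beta\alpha$. Hence $\Phi_\theta(a,b)=0$, and $\theta$ is fully faithful.

For $m\in\mathcal G$, write $\alpha m\simeq\theta'n$. Then $m\oplus\nu m\simeq\beta\theta'n\simeq\theta\beta n$. As $\mathcal F$ is idempotent complete, the essential image of $\theta$ is closed under retracts, so it contains $m$.
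\end{proof}

\begin{prop}\label{prop:criterion}
Let $\K$ be a 2-ring and put $\E=\Gamma(\one)$.
\begin{enumerate}[label=(\arabic*)]
\item If $A$ is dominated by $\one$, then $\Gamma(A)\otimes_\E\Gamma(M)\to\Gamma(A\otimes M)$ is an equivalence for all $M\in\K$.
\item If $\K$ is rigidly generated by objects $A_i$ that are dominated by $\one$, then $\Gamma:\K\to\Mod_\E(\V)$ is a symmetric monoidal equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $M$. As a function of $A$, the map in (1) is a functor $\K\to\Fun(\Delta^1,\V)$. It preserves finite direct sums and sends $\one$ to an equivalence. Now apply Lemma \ref{lem:key}.

The functor in (2) has the symmetric monoidal left adjoint
\begin{equation}\label{eq:L}
L(N)=uN\otimes_{u\E}\one.
\end{equation}
By condition (a) in Definition \ref{defn:2ring}, $\Gamma L$ preserves colimits and the unit $\id\to\Gamma L$ is an equivalence on free modules. So the unit is an equivalence. It follows that $\Gamma$ inverts the counit $\epsilon_M:L\Gamma M\to M$. By (1), the map $\Gamma(A_i\otimes\epsilon_M)\simeq\Gamma(A_i)\otimes_\E\Gamma(\epsilon_M)$ is an equivalence for every $i$. By condition (b), $\epsilon_M$ is an equivalence.
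\end{proof}

\subsection{Descent along split algebras}

The next lemma is well known for stable categories \cite[Section 3]{Mat}. We include the proof because 2-rings are not stable. A limit is \emph{absolute} if every functor preserves it.

\begin{lem}\label{lem:descent}
Let $R$ be a commutative algebra in a 2-ring $\K$, and suppose that the unit $\one\to R$ has a retraction in $\K$. Then $\one$ is an absolute limit of the \v{C}ech nerve $R^{\otimes\bullet+1}$, and
\[\K\simeq\Tot\Mod_{R^{\otimes\bullet+1}}(\K).\]
\end{lem}
\begin{proof}
The identity functor of $\K$ is a retract of $R\otimes-$. So the augmented \v{C}ech nerve is a retract of its tensor product with $R$, which is split. This proves the first claim. It also shows that base change to $R$ is conservative.

Let $M^\bullet$ be a cosimplicial object such that $R\otimes M^\bullet$ is split. Then $M^\bullet$ is a retract of a diagram that has an absolute limit. Since $\K$ is idempotent complete, $M^\bullet$ has an absolute limit too. In particular, base change preserves this limit.

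Finally, for $[m]\to[n]$ in $\Delta$, the square formed by the cofaces $d^0:R^{\otimes m+1}\to R^{\otimes m+2}$ and $d^0:R^{\otimes n+1}\to R^{\otimes n+2}$ is a pushout of commutative algebras. The corresponding square of module categories is therefore right adjointable. These are the hypotheses of the descent criterion \cite[Corollary 4.7.5.3]{HA}, in its dual form.
\end{proof}

\section{Wick algebras}\label{sect:wick}

In this section we construct a split algebra over which any given dualizable objects become dominated by the unit. The combinatorics takes place in a 1-category, which supplies all the higher coherences.

\subsection{Matchings}

Fix a small set $I$. A \emph{labelled set} is a finite set $T$ with a map $T\to I\times\{+,-\}$. A \emph{matching} of $T$ is a possibly empty set $\mu$ of disjoint two-element subsets of $T$, each of which has the labels $(i,+)$ and $(i,-)$ for some $i$. We write $M(T)$ for the finite set of matchings, and $T_\mu\subseteq T$ for the set of elements that $\mu$ leaves unmatched.

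\begin{defn}
Let $\B$ be the 1-category of labelled sets in which a morphism $T\to S$ is a pair $(\mu,\sigma)$, with $\mu\in M(T)$ and $\sigma:T_\mu\to S$ a label-preserving bijection. Composition is given by
\[(\mu',\sigma')\circ(\mu,\sigma)=(\mu\cup\sigma^{-1}\mu',\ \sigma'\sigma).\]
Disjoint union makes $\B$ symmetric monoidal.
\end{defn}

When $I$ is a point, this is the downward walled Brauer category of \cite{SS}.

\begin{lem}\label{lem:brauer}
Let $(A_i)_{i\in I}$ be dualizable objects of a symmetric monoidal category $\K$. There is a symmetric monoidal functor $\B\to\K$, $T\mapsto A_T$, that sends the singletons $(i,+)$ and $(i,-)$ to $A_i$ and $A_i^\vee$, and sends the unique morphism $(i,+)\sqcup(i,-)\to\emptyset$ to the evaluation.
\end{lem}
\begin{proof}
First let $I$ be a point. In the category $\mathrm{Bord}_1$ of oriented one-dimensional bordisms, consider the bordisms in which every component is an interval with at least one incoming end. They are closed under composition and disjoint union, and their diffeomorphism groups relative to the boundary are contractible. So they form a symmetric monoidal subcategory equivalent to $\B$. The cobordism hypothesis in dimension one \cite{Lur,Har1} says that a dualizable object, with its duality data, is the image of the positive point under a symmetric monoidal functor out of $\mathrm{Bord}_1$. We restrict that functor to $\B$.

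For general $I$, the category $\B$ is the filtered colimit, over finite subsets of $I$, of products of copies of the category just considered. This is their coproduct as symmetric monoidal categories, and the claim follows.
\end{proof}

We make $M$ into a functor from $\B$ to finite sets and partially defined maps. A morphism $(\mu,\sigma):T\to S$ acts by
\[M(T)\dashrightarrow M(S),\qquad\lambda\mapsto\sigma(\lambda\setminus\mu),\quad\text{defined when }\mu\subseteq\lambda.\]
For $\lambda\in M(T\sqcup T')$, let $\lambda|_T$ consist of the pairs of $\lambda$ that are contained in $T$. We get maps
\begin{equation}\label{eq:restriction}
M(T\sqcup T')\to M(T)\times M(T'),\qquad\lambda\mapsto(\lambda|_T,\lambda|_{T'}).
\end{equation}

\begin{lem}\label{lem:oplax}
The maps \eqref{eq:restriction} and the bijection $M(\emptyset)=*$ make $M$ an oplax symmetric monoidal functor, for the cartesian product of sets.
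\end{lem}
\begin{proof}
We have $\mu\cup\sigma^{-1}\mu'\subseteq\lambda$ if and only if $\mu\subseteq\lambda$ and $\mu'\subseteq\sigma(\lambda\setminus\mu)$. This shows that $M$ is a functor. For $\mu\in M(T)$ and $\mu'\in M(T')$, we have $\mu\sqcup\mu'\subseteq\lambda$ if and only if $\mu\subseteq\lambda|_T$ and $\mu'\subseteq\lambda|_{T'}$, and in that case deleting $\mu\sqcup\mu'$ commutes with restriction. So \eqref{eq:restriction} is natural. Both composites $M(T\sqcup T'\sqcup T'')\to M(T)\times M(T')\times M(T'')$ restrict a matching to the three subsets, which gives coassociativity. Symmetry and counitality are immediate.
\end{proof}

\subsection{Construction of the Wick algebra}

Let $\CMon$ be the category of commutative monoids in spaces, not necessarily grouplike. It is the initial semiadditive presentably symmetric monoidal category \cite{GGN}. Write $F[Y]$ for the free commutative monoid on a space $Y$. On finite sets, $F$ extends to a symmetric monoidal functor from spans of finite sets to $\CMon$ \cite{Har2}.

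The spans $Y\leftarrow Z\hookrightarrow Y'$ with injective right leg form a symmetric monoidal subcategory. It is a 1-category, namely the opposite of the category of partial maps. A partial map $\phi:Y'\dashrightarrow Y$ acts by
\[F[Y]\to F[Y'],\qquad[y]\mapsto\sum_{\phi(y')=y}[y'].\]
Lemma \ref{lem:oplax} therefore gives a lax symmetric monoidal functor
\[w:\B^\op\to\CMon,\qquad w(T)=F[M(T)].\]
Equivalently, $w$ is a commutative algebra in $\U=\Fun(\B^\op,\CMon)$ under Day convolution. Its product sends $[\lambda]\otimes[\lambda']$ to the sum of all matchings of $T\sqcup T'$ that restrict to $\lambda$ and $\lambda'$. This is Wick's formula.

\begin{prop}\label{prop:wick}
Let $(A_i)_{i\in I}$ be a small family of dualizable objects in a 2-ring $\K$. There is a commutative algebra $W$ in $\K$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item As an object of $\K$,
\[W\simeq\colim_{T\in\B^\simeq}A_T\simeq\coprod_{[T]}(A_T)_{h\Aut(T)},\]
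and the unit is the inclusion of the summand $T=\emptyset$. In particular, $W\simeq\one\oplus W^+$.
\item For every $i$, the module $W\otimes A_i$ is dominated by $W$ in $\Mod_W(\K)$.
\end{enumerate}
We call $W$ the \emph{Wick algebra} of the family.
\end{prop}
\begin{proof}
Let $y:\B\to\U$ be the symmetric monoidal Yoneda functor, $y(S)=F[\B(-,S)]$. Among cocomplete symmetric monoidal categories, $\U$ is the coproduct of $\CMon$ and of presheaves of spaces on $\B$. Hence Lemma \ref{lem:brauer} and the functor $\CMon\to\PrSt_\omega\to\V\to\K$ give a colimit-preserving symmetric monoidal functor $a:\U\to\K$ with $a(y(T))=A_T$. We put $W=a(w)$.

As a functor on $\B^\op$, $w$ is obtained by applying $F$ to the presheaf of sets $M$, on which $(\mu,\sigma)$ acts by $\lambda\mapsto\mu\cup\sigma^{-1}\lambda$. The empty matchings define a map of presheaves of spaces
\[\colim_{S\in\B^\simeq}\B(-,S)\to M.\]
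At $T$, the source is the groupoid of morphisms $(\mu,\sigma):T\to S$ with varying target, and the map records $\mu$. Two such morphisms are isomorphic exactly when they have the same $\mu$, and the isomorphism is then unique. So the map is an equivalence. Applying $F$ and $a$ gives (1). Write $e_S:A_S\to W$ for the resulting maps; then $e_\emptyset$ is the unit.

Fix $i$, and abbreviate $A=A_i$. Let $e_+:A\to W$, $e_-:A^\vee\to W$ and $e_{+-}:A\otimes A^\vee\to W$ be the maps for the labelled sets $(i,+)$, $(i,-)$ and their union $S$. The set $S$ has two matchings, the empty one and the full one, and both restrict to the empty matchings of the two singletons. The product of these two empty matchings in $w$ is therefore $[\text{empty}]+[\text{full}]\in w(S)$. The element $[\text{full}]$ is the image of the unit under $w(\emptyset)\to w(S)$. If $m$ is the multiplication of $W$, the Yoneda lemma now gives
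\begin{equation}\label{eq:wick}
m\circ(e_+\otimes e_-)\simeq e_\emptyset\circ\ev+e_{+-}.
\end{equation}

Let $\alpha:W\otimes A\to W$ be the $W$-linear extension of $e_+$. Let $\beta:W\to W\otimes A$ be the $W$-linear extension of $(e_-\otimes\id)\circ\coev:\one\to W\otimes A$. Then $\beta\alpha$ is the $W$-linear extension of
\[A\xrightarrow{\id\otimes\coev}A\otimes A^\vee\otimes A\xrightarrow{m(e_+\otimes e_-)\otimes\id}W\otimes A.\]
By \eqref{eq:wick} this is a sum of two maps, and by the triangle identity the first one is $e_\emptyset\otimes\id_A$. Its $W$-linear extension is the identity of $W\otimes A$. So $\beta\alpha\simeq\id+\nu$ for some $\nu$, which proves (2).
\end{proof}

\subsection{Tannaka duality}

By a \emph{Hopf algebroid} we mean a cosimplicial object $\E^\bullet$ of $\CAlg(\V)$ that is a groupoid object in the opposite category. Its category of comodules is $\Tot\Mod_{\E^\bullet}(\V)$.

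\begin{thm}\label{thm:tannaka}
Let $\K$ be a rigidly generated 2-ring. There are a Hopf algebroid $\E^\bullet$ and an equivalence of 2-rings
\[\K\simeq\Tot\Mod_{\E^\bullet}(\V).\]
Put $\E=\E^0$. The projection $\omega:\K\to\Mod_\E(\V)$ has the following properties.
\begin{enumerate}[label=(\arabic*)]
\item It is conservative. For $A$ dualizable, $\Hom(A,M)\to\Hom(\omega A,\omega M)$ is the inclusion of a direct factor.
\item Every morphism of 2-rings $\omega':\K\to\Mod_{\mathcal F}(\V)$ becomes a base change of $\omega$ after extension of scalars along a map of commutative algebras $\mathcal F\to\mathcal F'$ that splits as a map of $\mathcal F$-modules.
\end{enumerate}
\end{thm}
\begin{proof}
Let $W$ be the Wick algebra of a generating family $(A_i)$, and let $R$ be any commutative algebra that receives a map from $W$. By Proposition \ref{prop:wick}(2) and base change, each $R\otimes A_i$ is dominated by $R$. So Proposition \ref{prop:criterion}(2) gives an equivalence $\Mod_{\Gamma(R)}(\V)\simeq\Mod_R(\K)$. It is natural in $R$ by the formula \eqref{eq:L}.

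Put $\E^\bullet=\Gamma(W^{\otimes\bullet+1})$. The case $R=W$ shows that $\Gamma$ preserves pushouts of commutative algebras over $W$. The \v{C}ech nerve is a groupoid object, and the squares expressing this are such pushouts. So $\E^\bullet$ is a Hopf algebroid. Lemma \ref{lem:descent} gives the equivalence, with $\omega=\Gamma(W\otimes-)$.

Base change to $W$ is conservative. The functor in (1) is $\Gamma(A^\vee\otimes M)\to\Gamma(W\otimes A^\vee\otimes M)$, which is the inclusion of a direct factor because $W\simeq\one\oplus W^+$.

For (2), take $\mathcal F'=\omega'(W)$. The composite $\K\to\Mod_{\mathcal F'}(\V)$ factors through a morphism of 2-rings out of $\Mod_W(\K)\simeq\Mod_\E(\V)$. By \eqref{eq:L}, this morphism is base change along the induced map $\E\to\mathcal F'$.
\end{proof}

\section{K\"unneth formalisms}\label{sect:kunneth}

From now on $\V=\PrSt$. Morphisms of six-functor formalisms are natural transformations of lax symmetric monoidal functors.

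\subsection{Six-functor formalisms and kernels}

We recall the presentable 2-category of kernels, in the form that \cite[Section 2.2]{Aok} attributes to Dauser. Every object $X$ of $\Corr(\C)$ is self-dual. The coevaluation and evaluation are the correspondences
\[*\leftarrow X\xrightarrow{\Delta}X\times X\qquad\text{and}\qquad X\times X\xleftarrow{\Delta}X\to*.\]
Let $\mathcal P=\Fun(\Corr(\C)^\op,\PrSt)$ with Day convolution, and let $X\mapsto[X]$ be the symmetric monoidal Yoneda functor. Then $\mathcal P$ is a 2-ring, and $\Gamma$ is evaluation at $*$.

\begin{lem}\label{lem:psi}
The formula $\Psi(M)(X)=\Gamma([X]\otimes M)$ defines a symmetric monoidal equivalence $\Psi:\mathcal P\to\Fun(\Corr(\C),\PrSt)$.
\end{lem}
\begin{proof}
The functor $(X,M)\mapsto\Gamma([X]\otimes M)$ is lax symmetric monoidal, and hence so is $\Psi$, by the universal property of Day convolution. Duality and the Yoneda lemma give $\Psi(M)(X)\simeq M(X^\vee)$. So $\Psi$ is an equivalence of categories.

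It suffices to check that the lax structure maps are equivalences on the objects $uV\otimes[X]$, which generate under colimits. The coevaluation of $X$ identifies $\Psi(uV\otimes[X])$ with $V\otimes\Map(X^\vee,-)$. The product of the coevaluations of $X$ and $Y$ is that of $X\times Y$, so the structure map becomes the usual equivalence for the Day convolution of two corepresentable functors.
\end{proof}

Commutative algebras in $\Fun(\Corr(\C),\PrSt)$ are six-functor formalisms. We use $\Psi$ to regard them as commutative algebras in $\mathcal P$, and put $\K_D=\Mod_D(\mathcal P)$. We keep the notation $[X]$ for the free module $D\otimes[X]$. The following facts are now immediate.
\begin{itemize}
\item In $\K_D$ we have $\Gamma([X])\simeq D(X)$, as lax symmetric monoidal functors of $X$.
\item The 2-ring $\K_D$ is rigidly generated by the objects $[X]$, since colimits and tensors with objects of $\PrSt$ are computed pointwise.
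\item A commutative algebra $R$ in $\K_D$ is the same as a morphism of six-functor formalisms $D\to D'$, with $D'(X)=\Gamma([X]\otimes R)$. We have $\K_{D'}=\Mod_R(\K_D)$.
\end{itemize}

\begin{defn}
We say that $X$ has \emph{split diagonal} for $D$ if $\Delta_!\one\in D(X\times X)$ is a direct summand of $\eta\boxtimes\xi$ for some $\eta,\xi\in D(X)$.
\end{defn}

This property passes from $D$ to every formalism that receives a morphism from $D$.

\begin{lem}\label{lem:split}
An object $X$ has split diagonal if and only if $[X]$ is dominated by $\one$ in $\K_D$. If every object has split diagonal, then $D$ is a K\"unneth formalism.
\end{lem}
\begin{proof}
By duality, morphisms $[X]\to[Y]$ correspond to morphisms $\one\to[X\times Y]$, that is, to objects of $D(X\times Y)$. Sums of morphisms correspond to direct sums, and the identity of $[X]$ corresponds to the coevaluation, which is $\Delta_!\one$. If $\alpha:[X]\to\one$ and $\beta:\one\to[X]$ correspond to $\eta$ and $\xi$, then $\beta\alpha$ corresponds to $\eta\boxtimes\xi$. This proves the first claim. Proposition \ref{prop:criterion}(1) then gives $D(X)\otimes_{D(*)}D(Y)\simeq D(X\times Y)$.

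Now suppose that the diagonal of $S$ is a monomorphism. Restriction along the lax symmetric monoidal functor $\Corr(\C_{/S})\to\Corr(\C)$ gives a six-functor formalism $D_S$ on $\C_{/S}$, with the same categories and operations. For $X\to S$, the map $g:X\times_SX\to X\times X$ is a monomorphism. So the base change of $\Delta_X$ along $g$ is $\Delta_{X/S}$. It follows that $(\Delta_{X/S})_!\one\simeq g^*(\Delta_X)_!\one$ is a direct summand of $g^*(\eta\boxtimes\xi)=\eta\boxtimes_S\xi$. Thus $X$ has split diagonal for $D_S$, and the first paragraph applies to $D_S$.
\end{proof}

\subsection{The Wick extension}

\begin{defn}
Let $W\in\CAlg(\K_D)$ be the Wick algebra of the family $([X])_{X\in\C}$. The corresponding morphism of six-functor formalisms $\iota:D\to\tD$ is the \emph{Wick extension} of $D$. We write $\tD^n$ for the formalism that corresponds to $W^{\otimes n+1}$.
\end{defn}

\begin{thm}\label{thm:main}
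Let $D$ be a six-functor formalism on $\C$, and put $\E=\tD(*)$.
\begin{enumerate}[label=(\roman*)]
\item Every formalism $D'$ that receives a morphism from $\tD$ is K\"unneth, and satisfies $D'(X)\simeq\tD(X)\otimes_\E D'(*)$. In particular, $\tD$ and all $\tD^n$ are K\"unneth.
\item Each $\iota:D(X)\to\tD(X)$ is the inclusion of a direct factor, and $\iota$ commutes with $f^*$, $f_*$, $f_!$, $f^!$, $\otimes$ and internal homs.
\item We have $D\simeq\Tot\tD^\bullet$, and $\K_D$ is the category of comodules over the Hopf algebroid $\tD^\bullet(*)$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) By Proposition \ref{prop:wick}(2) and Lemma \ref{lem:split}, every object has split diagonal for $\tD$, and hence for $D'$. So $D'$ is K\"unneth. The formula for $D'(X)$ is Proposition \ref{prop:criterion}(1), applied in $\K_{\tD}$ to $A=[X]$ and $M=D'$.

(ii) As a morphism of formalisms, $\iota$ commutes with $f^*$, $f_!$ and $\otimes$. The decomposition $W\simeq\one\oplus W^+$ holds in $\K_D$. It therefore gives decompositions
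\[\tD(X)\simeq D(X)\times D^+(X),\qquad D^+(X)=\Gamma([X]\otimes W^+),\]
which are $D(X)$-linear and natural in $X\in\Corr(\C)$. So each of the functors $f^*$, $f_!$ and $\iota(A)\otimes-$ for $\tD$ is the product of the corresponding functor for $D$ and a functor for $D^+$. The right adjoint of a product of functors is the product of the right adjoints. Hence the canonical maps
\[\iota f_*\to f_*\iota,\qquad\iota f^!\to f^!\iota,\qquad\iota\,\mathrm{hom}(A,B)\to\mathrm{hom}(\iota A,\iota B)\]
are equivalences.

(iii) Apply $\Gamma([X]\otimes-)$ to the absolute limit in Lemma \ref{lem:descent}. This gives $D(X)\simeq\Tot\tD^\bullet(X)$, and limits of formalisms are computed pointwise. The second claim is Theorem \ref{thm:tannaka} for $\K_D$.
\end{proof}

\begin{cor}
The $\E$-module $\tD(X)$ is self-dual, and integral transforms give an equivalence
\[\tD(X\times Y)\simeq\Fun^L_\E(\tD(X),\tD(Y)).\]
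For $K\in D(X\times X)$ and $p:X\to*$, the $\E$-linear trace of the transform with kernel $\iota K$ is $\iota(p_!\Delta^*K)$. In particular, the Hochschild homology of $\tD(X)$ over $\E$ is the compactly supported cohomology $p_!\one$ of $X$ in the original formalism.
\end{cor}
\begin{proof}
The functor $\tD:\Corr(\C)\to\Mod_\E(\PrSt)$ is symmetric monoidal, so it preserves the self-duality of $X$. The trace of an endomorphism is the evaluation applied to its kernel, and the evaluation is $p_!\Delta^*$.
\end{proof}

\begin{rmk}\label{rmk:base}
The category $\E$ has no exact symmetric monoidal functor to complexes over a field. For $X=*$, the proof gives $\eta,\xi\in\E$ and maps $c:\one\to\eta\otimes\xi$ and $r:\eta\otimes\xi\to\one$ with $rc=\id$. The object $(\eta\otimes\xi)^{\otimes n}$ is a direct sum indexed by matchings, and $c^{\otimes n}$ includes the summand of one perfect matching. If $n\geq2$ and $\gamma$ permutes the copies of $\xi$ cyclically, then $r^{\otimes n}\gamma$ projects onto the summand of a different one. So $r^{\otimes n}\gamma c^{\otimes n}=0$. Over a field, $c$ and $r$ would give an operator $P$ of finite rank whose supertrace is nonzero, while $P^n$ has supertrace zero for all $n\geq2$. This contradicts the linear independence of the sequences $(\lambda^n)_{n\geq2}$ for distinct $\lambda\neq0$.
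\end{rmk}

\section{Local six-functor formalisms and locally compact fields}\label{sect:local}

Let $k$ be a field or $\mathbb Z$, and let $\Var_k$ be the 1-category of reduced separated schemes of finite type over $k$. We call its objects varieties, and we call them complete if they are proper over $k$.

\subsection{Local six-functor formalisms}

We use the following two results of Dauser and Kuijper \cite{DK}, for the Nagata setup of open immersions and proper morphisms.
\begin{enumerate}[label=(N\arabic*)]
\item A six-functor formalism is \emph{Nagata} in the sense of \cite{Kui} if and only if proper morphisms are cohomologically proper and open immersions are cohomologically \'etale.
\item Restriction to inverse images identifies the space of Nagata six-functor formalisms with the space of functors $\Var_k^\op\to\CAlg(\PrSt)$ with the following properties. For an open immersion $j$, the functor $j^*$ has a left adjoint $j_!$. For a proper morphism $p$, the right adjoint $p_*$ preserves colimits. Both adjoints satisfy base change and the projection formula. If $j',p'$ are the base changes of $j,p$ along each other, then $j_!p'_*\to p_*j'_!$ is an equivalence.
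\end{enumerate}
Following \cite{Kui}, a Nagata formalism $D$ is \emph{local} if $D(\emptyset)=0$ and
\[D(U)\xrightarrow{j_!}D(X)\xrightarrow{i^*}D(Z)\]
is a fiber sequence for every open immersion $j:U\to X$ with closed complement $i:Z\to X$.

\begin{lem}\label{lem:local}
If $D$ is local, then so are $\tD$ and all $\tD^n$.
\end{lem}
\begin{proof}
Cohomological properness and \'etaleness of a morphism are defined by asking that certain unit kernels have adjoints in the 2-categories of kernels, for the morphism and for its iterated diagonals \cite[Lecture VI]{Sch}, \cite[Section 4]{HM}. A morphism of formalisms induces 2-functors between these 2-categories, so it preserves both properties. By (N1), all $\tD^n$ are Nagata.

In $\PrSt$, colimits indexed by a space agree naturally with limits \cite[Example 4.3.11]{HL}. Since the objects $[X]$ are self-dual, Proposition \ref{prop:wick}(1) gives
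\[\tD(X)\simeq\lim_{T\in\B^\simeq}D(X\times X_T),\]
naturally in $X\in\Corr(\Var_k)$. Here $X_T$ is the product of the varieties that label $T$. The functor $-\times X_T$ preserves $\emptyset$ and open-closed decompositions, and limits preserve fiber sequences. So $\tD$ is local. For $\tD^n$, use the index groupoid $(\B^\simeq)^{n+1}$.
\end{proof}

\subsection{Locally compact fields}

Fix $\E\in\CAlg(\PrSt)$, and let $\Aff_\E$ be the opposite of the category of commutative $\E$-algebras in $\PrSt$. We write $\Sh(T)$ for the category that corresponds to $T\in\Aff_\E$. Thus $\Sh(*)=\E$ and $\Sh(\emptyset)=0$. We call a morphism $f:T'\to T$
\begin{itemize}
\item \emph{proper} if $f_*$ preserves colimits and is $\Sh(T)$-linear,
\item a \emph{closed immersion} if it is proper and $f_*$ is fully faithful,
\item an \emph{open immersion} if $f^*$ has a fully faithful $\Sh(T)$-linear left adjoint $f_!$.
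\end{itemize}
Relative tensor products preserve linear adjunctions. So these classes are stable under base change, and the adjoints $f_*$ and $f_!$ commute with base change. The classes are also stable under composition.

We recall some facts from \cite[Lectures V and VI]{CS}. Open and closed immersions are monomorphisms. They come in complementary pairs $(j,i)$, characterized by a cofiber sequence $j_!\one\to\one\to i_*\one$. The functors $j^*$ and $i^*$ are then jointly conservative, and the kernel of $i^*$ is the image of $j_!$. A morphism factors through $i$ if and only if the pullback of $j$ along it is empty. The opens of $T$ form a distributive lattice, compatibly with pullback, and $U\mapsto\Sh(U)$ is a sheaf for finite open covers.

Conversely, one can glue. Given open immersions $U_{12}\to U_1$ and $U_{12}\to U_2$, define $T$ by $\Sh(T)=\Sh(U_1)\times_{\Sh(U_{12})}\Sh(U_2)$. Extension by zero gives linear fully faithful left adjoints to the two projections. So $U_1$ and $U_2$ are opens that cover $T$, with intersection $U_{12}$. By induction, a sheaf on $\Aff_\E$ is representable if it has a finite cover by representable open subsheaves.

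A \emph{$k$-algebra object} in $\Aff_\E$ is a product-preserving functor from the affine spaces over $k$ to $\Aff_\E$. We denote it by its value $R$ at $\mathbb A^1$. Let $R^\times$ be the fiber of the multiplication $R\times R\to R$ over $1$.

\begin{defn}\label{defn:field}
A \emph{locally compact field} over $\E$ is a $k$-algebra object $R$ in $\Aff_\E$ such that
\begin{enumerate}
\item[(F)] the origin $*\to R$ is a closed immersion, and $R^\times\to R$ is the complementary open immersion,
\item[(P)] the projective line, obtained by gluing two copies of $R$ along the inversion of $R^\times$, is proper over $*$.
\end{enumerate}
\end{defn}

The name comes from the example in which $\Sh(R)$ is the category of sheaves on a locally compact topological field over $k$.

The diagonal of $R$ is the pullback of the origin along subtraction, so it is a monomorphism. Hence $R(T)=\Map(T,R)$ is an ordinary $k$-algebra, and the constructions below take place among presheaves of sets.

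\begin{lem}\label{lem:transmutation}
Let $R$ be a locally compact field. There is a functor $\Var_k\to\Aff_\E$, $X\mapsto X^R$, with $X^R(T)=X(R(T))$ for affine $X$. It preserves finite limits, the empty object, open-closed decompositions and proper morphisms.
\end{lem}
\begin{proof}
\emph{Construction.} Let $|T|$ be the spectral space whose quasi-compact opens are the opens of $T$. Then $R$ defines a sheaf of $k$-algebras on $|T|$. For $f\in R(T)$, let $T_f$ be the preimage of $R^\times$. By (F), $f=0$ if and only if $T_f=\emptyset$. This shows that $R(T)$ is reduced, and that it is zero only for $T=\emptyset$. On the closed complement of $T_f\cup T_{1-f}$ we have $1=0$, so $T=T_f\cup T_{1-f}$. Thus $(|T|,R)$ is a reduced locally ringed space, functorially in $T$.

Let $X^R(T)$ be the set of morphisms $(|T|,R)\to X$ of locally ringed spaces over $k$. This is a sheaf in $T$, and $\emptyset^R=\emptyset$. It preserves finite limits in $X$, because limits in $\Var_k$ are the reductions of limits of schemes. For affine $X$ it equals $X(R(T))$, and it is represented by a fiber of a map $R^n\to R^m$.

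Let $U\subseteq X$ be open with complement $Z$, and let $x\in X^R(T)$. Locally on $T$, the preimage of $U$ is $T_{f_1}\cup\dots\cup T_{f_r}$, where the $f_s$ are the pullbacks of local equations for $Z$. So $U^R$ is an open subsheaf of $X^R$. A finite affine cover now shows that $X^R$ is representable. Moreover, $x$ factors through $Z^R$ if and only if all $f_s$ vanish, which happens if and only if the preimage of $U$ is empty. So $Z^R$ is the closed complement of $U^R$.

\emph{Proper morphisms.} Call $Y$ \emph{compact} if $Y^R\to*$ is proper. By (P), closed subvarieties of $(\mathbb P^1)^N$ are compact. If $Y$ is compact, then $g^R$ is proper for every $g:Y\to X$, since $g$ is a closed immersion $Y\to Y\times X$ followed by a projection. By Nagata compactification, every proper morphism is a base change of a morphism between complete varieties. It remains to show that complete varieties are compact.

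Let $X$ be complete and nonempty. By Chow's lemma, one of its irreducible components has a birational modification $X'\subseteq\mathbb P^n$, and we may assume that no coordinate $x_a$ vanishes identically on $X'$. Let $Y$ be the closure of the image of the rational map
\[X'\dashrightarrow\prod_{a<b}\mathbb P^1,\qquad x\mapsto(x_a:x_b)_{a<b}.\]
Then $Y$ is compact and birational to $X'$. Each local ring of $Y$ contains $x_a/x_b$ or $x_b/x_a$ for all $a,b$. So for some $b$ it contains all $x_a/x_b$, and $Y\dashrightarrow X'$ is a morphism. We obtain a morphism $g:Y\to X$ that is an isomorphism over a nonempty open $U\subseteq X$.

Let $i:Z\to X$ be the complement of $U$, and let $h:g^{-1}(Z)\to X$ be the induced map. The variety $g^{-1}(Z)$ is closed in $Y$, hence compact. By noetherian induction we may assume that $Z$ is compact. For $A\in\Sh(X^R)$, the natural map
\[A\to g_*g^*A\times_{h_*h^*A}i_*i^*A\]
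is an equivalence, as one checks on $U^R$ and on $Z^R$ using base change. Pushing forward along $p:X^R\to*$ expresses $p_*$, as a lax $\E$-linear functor, as a fiber product of three colimit-preserving $\E$-linear functors. So $X$ is compact.
\end{proof}

\subsection{Reducing to the affine line}

\begin{prop}\label{prop:classification}
Evaluation at $\mathbb A^1$ is an equivalence from the space of local K\"unneth formalisms $D$ on $\Var_k$, equipped with an identification $D(*)\simeq\E$, to the groupoid of locally compact fields over $\E$. Its inverse sends $R$ to $D_R(X)=\Sh(X^R)$.
\end{prop}
\begin{proof}
Let $R$ be a locally compact field. By Lemma \ref{lem:transmutation}, the functor $D_R$ has the adjoints required in (N2), and they satisfy base change and the projection formula. The map $j_!p'_*\to p_*j'_!$ is an equivalence on the open subvariety, and both sides vanish on its complement by base change. So $D_R$ extends uniquely to a Nagata formalism. This formalism is local and K\"unneth, because $X\mapsto X^R$ preserves the empty object, open-closed decompositions and fiber products.

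Conversely, let $D$ be local and K\"unneth, and define $G:\Var_k\to\Aff_\E$ by $\Sh(G(X))=D(X)$. The K\"unneth formula says that $G$ preserves finite limits. In particular its values represent presheaves of sets, and $R=G(\mathbb A^1)$ is a $k$-algebra object. Since $D$ is local, $G$ preserves the empty object, open-closed decompositions and proper morphisms. This gives (F). It also shows that $G$ preserves finite open covers, because these are the families whose complements have empty intersection. Applying this to $\mathbb P^1$ gives (P).

For affine $X$, the functions on $X$ define a natural map $G(X)\to X^R$. It is an isomorphism, since $X$ is a fiber of a map of affine spaces. Both functors preserve open covers and intersections, so these isomorphisms glue uniquely to an isomorphism of functors on $\Var_k$. By (N2), the two constructions are inverse to each other.
\end{proof}

\begin{thm}\label{thm:line}
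Let $D$ be a local six-functor formalism on $\Var_k$. There are a Hopf algebroid $\E^\bullet$ and locally compact fields $R_n$ over $\E^n$, compatible with base change along all cosimplicial structure maps, such that
\[D\simeq\Tot D_{R_\bullet}.\]
The morphism $D\to D_{R_0}$ is the inclusion of a direct factor on every variety, and it commutes with all six operations.
\end{thm}
\begin{proof}
By Theorem \ref{thm:main}(i) and Lemma \ref{lem:local}, each $\tD^n$ is local and K\"unneth. By Proposition \ref{prop:classification}, it is $D_{R_n}$ for a locally compact field $R_n$ over $\E^n=\tD^n(*)$. The formula in Theorem \ref{thm:main}(i) shows that $R_n$ is the base change of $R_0$ along each of the structure maps $\E^0\to\E^n$. This implies compatibility with all structure maps. The remaining claims are Theorem \ref{thm:main}(ii) and (iii).
\end{proof}

Stable motivic homotopy theory is a local six-functor formalism \cite{Ayo,DK}. We conclude the following.

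\begin{cor}
There are a presentably symmetric monoidal stable category $\E$, a locally compact field $R$ over $\E$, and fully faithful realization functors
\[\SH(X)\to\Sh(X^R),\qquad X\in\Var_k,\]
that commute with all six operations. The 2-category $\K_{\SH}$ of 2-motives is the category of comodules over a Hopf algebroid $\E^\bullet$ with $\E^0=\E$. \qed
\end{cor}

\begin{thebibliography}{Har12}
\bibitem[Aok26]{Aok} K. Aoki, \emph{Berkovich 2-motives and normed ring stacks}, arXiv:2603.01877.
\bibitem[Ayo07]{Ayo} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque 314, 315 (2007).
\bibitem[BFN10]{BFN} D. Ben-Zvi, J. Francis and D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Bha22]{Bha} B. Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, 2022.
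\bibitem[CS22]{CS} D. Clausen and P. Scholze, \emph{Condensed mathematics and complex geometry}, lecture notes, 2022.
\bibitem[Del02]{Del} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002).
\bibitem[DK24]{DK} A. Dauser and J. Kuijper, \emph{Uniqueness of six-functor formalisms}, arXiv:2412.15780.
\bibitem[GGN15]{GGN} D. Gepner, M. Groth and T. Nikolaus, \emph{Universality of multiplicative infinite loop space machines}, Algebr. Geom. Topol. 15 (2015).
\bibitem[GJF19]{GJF} D. Gaiotto and T. Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.
\bibitem[GRV26]{GRV} D. Gaitsgory, N. Rozenblyum and Y. Varshavsky, \emph{Applications of (higher) categorical trace I, II}, preprints; part II is arXiv:2603.26957.
\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem[Har12]{Har1} Y. Harpaz, \emph{The cobordism hypothesis in dimension 1}, arXiv:1210.0229.
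\bibitem[Har20]{Har2} Y. Harpaz, \emph{Ambidexterity and the universality of finite spans}, Proc. Lond. Math. Soc. 121 (2020).
\bibitem[HL13]{HL} M. Hopkins and J. Lurie, \emph{Ambidexterity in $K(n)$-local stable homotopy theory}, preprint, 2013.
\bibitem[HM24]{HM} C. Heyer and L. Mann, \emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.
\bibitem[HRS24]{HRS} T. Hemo, T. Richarz and J. Scholbach, \emph{A categorical K\"unneth formula for constructible Weil sheaves}, Algebra Number Theory 18 (2024).
\bibitem[Jan97]{Jan} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.
\bibitem[Kes25]{Kes} Y. Kesting, \emph{Categorical K\"unneth formulas for analytic stacks}, arXiv:2507.08566.
\bibitem[Kui23]{Kui} J. Kuijper, \emph{An axiomatization of six-functor formalisms}, arXiv preprint, 2023.
\bibitem[Lur09]{Lur} J. Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008, International Press, 2009.
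\bibitem[LV26]{LV} M. Land and M. Volpe, \emph{Homology manifolds via six functor formalisms}, arXiv:2607.00236.
\bibitem[Mat16]{Mat} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).
\bibitem[Sch25]{Sch} P. Scholze, \emph{Six-functor formalisms}, arXiv:2510.26269.
\bibitem[SS15]{SS} S. Sam and A. Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015).
\end{thebibliography}

\end{document}
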